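\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\LR}[1]{{\langle {#1} \rangle }}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}

\title[The ZK equation in 4d: Large initial data]{The Zakharov--Kuznetsov equation in dimension four: Large initial data of critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q53, 35B40}
\keywords{global well-posedness, scattering, ground state, Zakharov--Kuznetsov equation}

\begin{document}
\begin{abstract}
In dimension four the Zakharov--Kuznetsov equation is mass-critical. We prove global well-posedness and scattering for all real data with $\|u_0\|_{L^2}\le\frac{\sqrt5}{4}\|Q\|_{L^2}$, where $Q$ is the ground state. No symmetry, decay or additional regularity is assumed. The ingredients are i) a critical trilinear estimate across the cone on which the dispersion degenerates, ii) a proof that a minimal non-scattering solution cannot wander in the transverse directions, and iii) a monotonicity formula which couples the fluxes of mass, energy and transverse momentum. Up to the conjectured threshold $\|Q\|_{L^2}$, we reduce scattering in $L^2$ to a weak decay property of $H^1$ solutions.
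\end{abstract}
\maketitle

\section{Introduction}

We study the Cauchy problem
\begin{equation}\label{eq:ZK}
\partial_t u+\partial_{1}(\Delta u+u^2)=0,\qquad u(0)=u_0,
\end{equation}
for a real-valued function of $(t,x)\in\R\times\R^4$. The sign of the nonlinearity is immaterial. In dimension three, \eqref{eq:ZK} is the model of Zakharov and Kuznetsov \cite{ZK} for long waves in a magnetized plasma. The flow preserves
\[
M(u)=\int u^2\,dx,\qquad E(u)=\int \tfrac12|\nabla u|^2-\tfrac13u^3\,dx ,
\]
and four is the dimension in which the scaling $u\mapsto r^2u(r^3t,rx)$ leaves $M$ unchanged. Let $Q$ be the positive radial $H^1$ solution of $\Delta Q-Q+Q^2=0$. It optimizes Weinstein's inequality \cite{We}
\begin{equation}\label{eq:GN}
\int|f|^3\,dx\le\frac32\,\frac{\|f\|_{L^2}}{\|Q\|_{L^2}}\,\|\nabla f\|_{L^2}^2 .
\end{equation}
The solitary wave $Q(x-te_1)$ does not disperse, and one expects that every solution of smaller mass does.

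Let us recall what is known. Local well-posedness in $H^s(\R^d)$ holds for $s>-1/4$ if $d=2$ \cite{Ki}, and for $s>(d-4)/2$ if $d\ge3$ \cite{HK2}. At the critical regularity, Herr and Kinoshita \cite{HK1} obtained scattering of small solutions for $d\ge5$, and for $d=4$ if the data are radial in the last three variables. Their paper is our starting point. More recent scattering results concern the final state problem for $d=3$ \cite{Se} and small solutions of the cubic equation for $d=2$ \cite{CK}. For the mass-critical Schr\"odinger equation, scattering below the ground state is due to Dodson \cite{Do1}. For the mass-critical generalized KdV equation, Dodson \cite{Do2} treated the defocusing case, building on \cite{KKSV} and on Tao's monotonicity formula \cite{Ta1}. The focusing case was settled very recently \cite{ZLL,gKdV}.

Two obstacles separate \eqref{eq:ZK} from these models. The Hessian of the dispersion relation degenerates on a cone, so the natural $L^3_{t,x}$ Strichartz estimate is not available. Moreover, Tao's formula fails already for the linear equation, because of two free waves the one with the higher frequency can be the slower one.

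A solution \emph{scatters} if it is global and $e^{-tS}u(t)$ converges in $L^2$ as $t\to\pm\infty$, where $S=-\partial_1\Delta$. The solution space $Y$ is defined in Subsection \ref{ss:not}. Our main result is the following.

\begin{thm}\label{thm:main}
Let $u_0\in L^2(\R^4)$ be real-valued with $M(u_0)\le\frac5{16}M(Q)$. Then \eqref{eq:ZK} has a unique solution $u\in C(\R;L^2)\cap Y(\R)$. It scatters, depends on $u_0$ in a locally Lipschitz way, and $\|u\|_{Y(\R)}$ is bounded by an absolute constant.
\end{thm}

The hypothesis reads $\|u_0\|_{L^2}\le 0.559\ldots\|Q\|_{L^2}$. Thus we do not reach the conjectured threshold. In the whole remaining range, however, we remove the critical regularity from the problem.

\begin{thm}\label{thm:red}
For $0<m\le M(Q)$ the following are equivalent.
\begin{enumerate}
\item[(a)] Every $L^2$ solution with $M(u)<m$ scatters.
\item[(b)] Every $H^1$ solution with $M(u)<m$ obeys $\liminf_{T\to\infty}\frac1T\int_0^T\|u\|_{L^3}^3\,dt=0$.
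\end{enumerate}
\end{thm}

We follow the concentration-compactness scheme of Kenig and Merle \cite{KM}, with three main ideas. First, waves with degenerate frequency travel along a fixed cone in physical space, and their resonant partners cross this cone transversally. Second, since $u^2\ge0$, a coherent structure which wanders in the transverse directions would emit long waves. This gives access to a transverse virial identity, of the kind known for the KP equation \cite{Sa}, without any symmetry. Third, adding this identity to Tao's functional restores positivity.

Section \ref{sec:tri} contains the trilinear estimate, and Section \ref{sec:loc} a refinement and the local theory. Theorems \ref{thm:red} and \ref{thm:main} are proved in Sections \ref{sec:min} and \ref{sec:rig}.

\subsection{Notation}\label{ss:not}
Write $x=(x_1,x')$, $\xi=(\xi_1,\xi')$, $\nabla'=\nabla_{x'}$ and $\varphi(\xi)=\xi_1|\xi|^2$. Then
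\[
\nabla\varphi=(3\xi_1^2+|\xi'|^2,\,2\xi_1\xi'),\qquad \det\nabla^2\varphi=16\xi_1^2(3\xi_1^2-|\xi'|^2).
\]
We call $\{|\xi'|^2=3\xi_1^2\}$ \emph{the cone}. The kernel of $m(D)e^{tS}$ is $K_m(t,x)$, and \emph{spectrum} means spatial Fourier support. The constants $C,\gamma>0$ may change from line to line.

For dyadic $\alpha=(N,\lambda,\delta)$, let $P_\alpha$ be a smooth projection to the compact set $A_\alpha$ where $|\xi|\sim N$, $|\xi_1|\sim\lambda$ and $|3\xi_1^2-|\xi'|^2|\sim\delta N^2$, with $\sum_{\lambda,\delta}P_\alpha=P_N$. Note that $\delta\ll1$ forces $\lambda\sim N$. For a bump function $m$ adapted to $A_\alpha$, stationary phase in the variables $(\xi_1/\lambda,\xi'/N)$ gives
\begin{equation}\label{eq:disp}
|K_m(t,x)|\lesssim\delta^{-C}(\lambda N)^{-1}|t|^{-2}.
\end{equation}

We use the spaces $U^p_S$, $V^2_S$ and the following facts from \cite{KT,HHK}. We have $U^2_S\subset V^2_S\subset U^q_S$ for $q>2$. If $\|u\|_{V^2_S}\le1$, then $u=\sum_{k\ge0}u_k$, where $u_k$ has spectrum in that of $u$ and is a free wave of norm $O(2^{-k})$ on each of $O(4^k)$ intervals. Hence
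\begin{equation}\label{eq:dec}
\|u_k\|_{U^2_S}\lesssim1,\qquad\|u_k\|_{U^3_S}\lesssim2^{-k/3}.
\end{equation}
Modulation cutoffs are bounded on $V^2_S$, and the part of $u$ with modulation $\gtrsim n$ is $O(n^{-1/2})$ in $L^2_{t,x}$. The $V^2_S$ norm of a Duhamel integral is estimated by pairing the source with $U^2_S$. We put
\[
\|u\|_{Y(I)}^2=\sum_N\|1_IP_Nu\|_{V^2_S}^2,\qquad \|u\|_{Z(I)}^5=\sum_NN^{-3}\|P_Nu\|_{L^5(I\times\R^4)}^5 .
\]
By \eqref{eq:disp}, $\|P_\alpha u\|_{L^3_{t,x}}\lesssim\delta^{-C}(\lambda N)^{-1/6}\|u\|_{U^3_S}$. By \cite[Theorem 2.1]{HK1},
\begin{equation}\label{eq:HK}
\||\partial_1|^{1/q}e^{tS}f\|_{L^q_tL^p_{x'}L^2_{x_1}}\lesssim\|f\|_{L^2},\qquad \tfrac2q+\tfrac3p=\tfrac32,\quad q\ge2 .
\end{equation}
With $q=4$, Bernstein's inequality and Littlewood--Paley theory in $\xi_1$, this yields
\begin{equation}\label{eq:L4}
\|P_Nu\|_{L^4_{t,x}}\lesssim N^{\frac14}\|P_Nu\|_{V^2_S},\qquad
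\|u\|_Z^5\lesssim\|u\|_Y^4\sup_NN^{-2}\|P_Nu\|_{L^\infty_{t,x}} .
\end{equation}
Finally, $I\sim J$ denotes the pairs of dyadic intervals, of equal length and comparable distance, in the Whitney decomposition of $\{t\ne t'\}$.

\section{Level set bounds and the trilinear estimate}\label{sec:tri}

\begin{thm}\label{thm:tri}
If $u_1,u_2,u_3$ have compact support in time and spectra in $A_{\alpha_j}$, then
\[
\lambda_{\max}\Big|\iint u_1u_2u_3\,dxdt\Big|\lesssim\Big(\frac{\lambda_{\min}}{N_{\max}}\,\delta_1\delta_2\delta_3\Big)^{\gamma}\prod_{j=1}^3\|u_j\|_{V^2_S}.
\]
\end{thm}

Let $A\subset\{|\xi|\sim n\}$. For $T>0$ put $\ell=(nT)^{1/2}+n^{-1}$ and $W^*(t,x)=\sup_{|y|\le\ell}|W(t,x+y)|$. A \emph{ray} is a line $t\mapsto(t,x-t\nabla\varphi(\xi))$ with $\xi\in A$.

\begin{lem}\label{lem:ray}
If $u$ has spectrum in $A$ and $W\ge0$ is supported in $|t|\lesssim T$, then
\[
\iint W|u|^2\lesssim\|u\|_{U^2_S}^2\,\sup_{\rm rays}\int W^*dt .
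\]
\end{lem}
\begin{proof}
It suffices to take $u=e^{tS}f$. Let $\phi\ge0$ be an $L^1$-normalized Schwartz function of width $\ell$ with $\phi\gtrsim\ell^{-4}$ on $|x|\le\ell$ and spectrum in $|\xi|\le1/\ell$. Then $W\lesssim W^**\phi$. Split $f=\sum f_q$ over cubes of side $1/\ell$ containing points $\xi_q\in A$. The waves $e^{tS}f_q$ are almost orthogonal with respect to the weight $W^**\phi$. Moreover, for $|t|\lesssim T$,
\[
|e^{tS}f_q(x)|^2\lesssim\int\ell^{-4}\LR{y/\ell}^{-5}|f_q(x+t\nabla\varphi(\xi_q)-y)|^2dy .
\]
The claim follows from Fubini's theorem.
\end{proof}

Define $\cL(A,B)$ as the supremum of $h\iint_{\{|u|>h\}}|e^{tS}g|^2$ over $h>0$, all $u$ with spectrum in $A$ and $\|u\|_{U^2_S}\le1$, and all $g$ with spectrum in $B$ and $\|g\|_{L^2}\le1$. For a multiplier $0\le m\le1$ which equals $1$ on $B$, let
\[
\kappa(T)=T\sup_{\rm rays}\int_T^{2T}K_m^*\,dt .
\]
Then, for every $T_0>0$,
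\begin{equation}\label{eq:schur}
h\iint_{\{|u|>h\}}|e^{tS}g|^2\lesssim hT_0+(hT_0)^{-1}\sup_{T\ge T_0}\kappa(T).
\end{equation}
Indeed, by $TT^*$ we have to bound convolution with $K_m$ on $L^2(\{|u|>h\})$. The part $|t|\le T_0$ of the kernel has norm $O(T_0)$. The part $|t|\sim T$ has norm $O(h^{-2}\kappa(T)/T)$, by Schur's test, $1_{\{|u|>h\}}\le h^{-2}|u|^2$ and Lemma \ref{lem:ray}. In particular $\cL(A,B)^2\lesssim\sup\kappa$, and \eqref{eq:disp} gives
\begin{equation}\label{eq:base}
\cL(A,A_\alpha)\lesssim\delta^{-C}(\lambda N)^{-1/2}.
\end{equation}
The levels are summed by the method of Keel and Tao \cite{KeT}.

\begin{lem}\label{lem:sum}
Suppose that $0\le m\le1$, $|K_{m^2}|\le H|t|^{-2}$ and $\cL(A,\supp m)\le L$. If $u$ has spectrum in $A$, then
\[
\iint|u|\,|m(D)v|^2\lesssim L\log^2(2+H/L^2)\,\|u\|_{U^2_S}\|v\|_{U^2_S}^2 .
\]
\end{lem}
\begin{proof}
We may assume that $v$ is a free wave and $\|u\|_{U^2_S}=1$, and we argue by duality. For $F\in L^2_{t,x}$ and dyadic $h$, let $F_h=1_{\{h<|u|\le2h\}}F$ and $D_{I,h}=\int_Ie^{-tS}m(D)(|u|^{1/2}F_h)\,dt$. If $|I|=T$, then $\|D_{I,h}\|^2\lesssim\min(hT,L)\|1_IF_h\|^2$, and $1_IF_h$ lives on a set of measure $O(Th^{-2})$. So for $I\sim J$,
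\[
|\LR{D_{I,h},D_{J,h'}}|\lesssim c(hT,h'T)\,\|1_IF_h\|\,\|1_JF_{h'}\|,
\]
where $c(a,b)^2=\min\{\min(a,L)\min(b,L),\,H^2/(ab)\}$. For fixed $(a,b)$ we sum over $T,I,J$ by Cauchy--Schwarz. It remains to note that $\sum_{a,b\in2^\Z}c(a,b)\lesssim L\log^2(2+H/L^2)$.
\end{proof}

Fix absolute constants $c_1\ll c_0\ll1$. A set $B\subset A_\alpha$ of diameter $O(c_1N)$ is \emph{degenerate} if its distance to the cone is $O(c_1N)$. Otherwise $\delta\sim1$.

\begin{lem}\label{lem:L}
Let $n,N\lesssim1$, and let $B\subset A_{(N,\lambda,\delta)}$ have diameter $O(c_1N)$. If $B$ is degenerate, assume that the angle between $A$ and $\pm B$ is at least $c_0$.
\begin{enumerate}
\item[(i)] If $n\gtrsim\lambda$, then $\cL(A,B)\lesssim(\lambda N)^{-1/2}$.
\item[(ii)] If $N\sim1$, $n\ll\lambda$ and $\operatorname{diam}B\lesssim n$, then $\cL(A,B)\lesssim\lambda^{-1/2}n^{1/12}$.
\item[(iii)] $\cL(A,B)\lesssim(\lambda n)^{-C}\delta^\gamma$.
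\item[(iv)] If $|\xi_1|\lesssim\mu$ on $A$, and $|\xi_1-a|\lesssim\mu$, $|\xi'|\gtrsim n$ on $B$ for some $a$, then $\cL(A,B)\lesssim(\lambda n\delta)^{-C}\mu^\gamma$.
\end{enumerate}
\end{lem}
\begin{proof}
We use multipliers supported in $|\xi|\lesssim1$ with $|\partial^\beta m|\lesssim\sigma^{-|\beta|}$, $\sigma\le c_1$. For $t\ge\sigma^{-9/4}$, integration by parts gives
\begin{equation}\label{eq:ns}
|K_m(t,x)|\lesssim t^{-3}\quad\text{unless}\quad\operatorname{dist}\big(-x/t,\nabla\varphi(\supp m)\big)\le\sigma .
\end{equation}

\emph{The kernel near the cone.} Let $m$ be supported within $O(c_1)$ of $(1,\sqrt3\omega_0)$, $|\omega_0|=1$. Assume that $\supp m$ lies either in a ball of radius $O(\sigma)$ or within $O(\sigma)$ of the cone. For $t\ge\sigma^{-9/4}$, the stationary phase expansion in $\xi'$ gives
\[
K_m(t,x)=t^{-3/2}\int e^{i\Phi(\xi_1)}b(\xi_1)\,d\xi_1+O(t^{-3}),\qquad \Phi=x_1\xi_1+t\xi_1^3-\frac{|x'|^2}{4t\xi_1}.
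\]
Here $|b'|\lesssim1/\sigma$, and $b$ vanishes unless $(\xi_1,-x'/(2t\xi_1))\in\supp m$. So $b$ has total variation $O(1)$. We have
\[
\Phi'=\Gamma+t\vartheta^2,\qquad\Gamma=x_1+\sqrt3|x'|,\qquad\vartheta=\sqrt3\xi_1-\frac{|x'|}{2t\xi_1},\qquad\vartheta'\sim1 .
\]
We apply van der Corput's lemma with the second derivative where $t\vartheta^2\ge\max(|\Gamma|/2,t^{1/3})$. Elsewhere we use the first derivative or the trivial bound. This gives
\[
|K_m(t,x)|\lesssim t^{-2}\min\big(t^{1/6},|t/\Gamma(x)|^{1/4}\big)+t^{-3}.
\]
By \eqref{eq:ns} this remains true if we redefine $\Gamma(x)=\sup(x_1-\sqrt3\,\omega\cdot x')$, the supremum over unit vectors $\omega=\omega_0+O(c_1)$. Along the ray with frequency $\xi\in A$, the function $x_1-\sqrt3\,\omega\cdot x'$ has derivative $-|\sqrt3\xi_1\omega-\xi'|^2$. By the angle condition, $\Gamma$ therefore decreases at a rate $\gtrsim n^2$ along every ray. For an interval $J\subset[T,2T]$ of length $\theta T$, with $T\ge\sigma^{-9/4}$, we conclude
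\begin{equation}\label{eq:cross}
T\int_JK_m^*\,dt\lesssim\frac{\theta^{3/4}}{n^{1/2}}+T^{1/6}\min\Big(\theta,\frac{\ell}{n^2T}\Big)+\frac1T\lesssim\frac{\theta^{2/3}}{n^{1/2}}+\frac1T .
\end{equation}

(i) By \eqref{eq:base} we may assume that $B$ is degenerate. After rescaling, $N\sim1$ and $n\gtrsim1$. Then \eqref{eq:cross} with $\sigma=c_1$, $\theta=1$ gives $\kappa\lesssim1$.

(ii) Let $m$ be a bump of width $\sigma\sim n$ around $\xi^0\in B$. We have
\[
|K_m|\lesssim n^4\big\langle(x+t\nabla\varphi(\xi^0))/(nt+n^{-1})\big\rangle^{-2},
\]
and rays have speed $O(n^2)$. So $\kappa(T)\lesssim n^5T^2+n^3T\lesssim n^{1/2}$ for $T\le\sigma^{-9/4}$. For larger $T$, \eqref{eq:ns} leaves only an interval of relative length $\theta\lesssim n$. Hence $\kappa\lesssim n^{1/6}$ by \eqref{eq:cross} if $B$ is degenerate, and $\kappa\lesssim n/\lambda$ by \eqref{eq:disp} if it is not.

(iii), (iv) In (iii) let $\sigma_0=\delta$, $\Lambda=(\lambda n)^{-1}$. In (iv) let $\sigma_0=\mu$, $\Lambda=(\lambda n\delta)^{-1}$. Implicit constants may now contain powers of $\Lambda$. By \eqref{eq:base} we may assume that $\sigma=\sigma_0^{1/10}$ is smaller than a large negative power of $\Lambda$. We claim that $m$ can be chosen with $\kappa(T)\lesssim\sigma^{1/2}$ for $T\ge\sigma^{-9/4}$.

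In (iii) we rescale to $N\sim1$ and localize to distance $\sigma$ from the cone. By \eqref{eq:ns} only $|\Gamma|\lesssim\sigma T$ matters, so \eqref{eq:cross} applies with $\theta\lesssim\sigma$.

In (iv) we localize to $|\xi_1-a|\le\sigma$. Then $|K_m|\lesssim t^{-2}$, and only the region
\[
|x'|\gtrsim T,\qquad\Big|tx_1+3a^2t^2+\frac{|x'|^2}{4a^2}\Big|\lesssim\sigma T^2
\]
matters. Along a ray, the last expression is a quadratic polynomial in $t$. If the ray meets the region, its constant term is $\gtrsim T^2$, because $x'$ moves with speed $O(\mu)$. So the ray spends time $O(\sigma^{1/2}T)$ there, which proves the claim.

For $h\le\sigma_0^{1/4}$ we use \eqref{eq:schur} with $T_0=\sigma^{1/4}/h\ge\sigma^{-9/4}$ and get the bound $\sigma^{1/4}$. For $h>\sigma_0^{1/4}$ we use $|\{|u|>h\}|\lesssim h^{-4}$, from \eqref{eq:L4}, and $|e^{tS}g|^2\lesssim|B|\lesssim\sigma_0$. This gives the bound $\sigma_0^{1/4}$.
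\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tri}]
Denote the left-hand side by $\mathcal T$ and normalize the $u_j$. By scaling and symmetry, $N_{\max}=1$ and $\lambda:=\lambda_1\sim\lambda_2\gtrsim\lambda_3=:\mu$. Put $n=N_3$, and note that $\max(N_1,N_2)\sim1$. After a finite decomposition, the spectra $A_j$ have diameter at most $c_1N_j$.

\emph{Case 1: for $i=1$ or $i=2$, one of $A_i,A_3$ is degenerate and $A_3$ makes an angle $\le2c_0$ with $\pm A_i$.} Then $\lambda\sim1$ and $\mu\sim n$. If $\xi^j\in A_j$ sum to zero, then $\sum\varphi(\xi^j)=12\xi^1_1\xi^2_1\xi^3_1+O(c_0n)$. So one factor has modulation $\gtrsim n$.

By orthogonality we localize $u_1,u_2$ to cubes of side $n$. Their $L^4$ norms are then $O(n^{1/2})$ by \eqref{eq:HK}. With \eqref{eq:L4}, an $L^2\times L^4\times L^4$ estimate gives $\mathcal T\lesssim n^{1/4}$. Alternatively, we use $L^{7/3}\times L^{7/2}\times L^{7/2}$ and interpolate the $L^2$ bound and the $L^{10/3}$ bound from \eqref{eq:HK} with $\|u_j\|_{L^\infty}\lesssim\delta_j^{1/2}$. This gives $\mathcal T\lesssim n^{-C}(\delta_1\delta_2\delta_3)^\gamma$. A geometric mean of the two bounds proves the claim.

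\emph{Case 2: otherwise.} Assume first that $\|u_j\|_{U^2_S}\le1$, and let $\Lambda=(\lambda n\delta_1\delta_2)^{-1}$. We combine
\[
\mathcal T^2\lesssim\lambda^2\iint|u_3||u_1|^2\iint|u_3||u_2|^2
\]
with Lemmas \ref{lem:sum} and \ref{lem:L}. If $n\gtrsim\lambda$, we use (i) and $N_1N_2\gtrsim\lambda$. If $n\ll\lambda$, we localize $u_1,u_2$ to cubes of side $n$ and use (ii). In both cases $\mathcal T\lesssim(\lambda n)^\gamma\log^2(2+\Lambda)$. By (iii), also $\mathcal T\lesssim(\lambda n)^{-C}(\delta_1\delta_2)^\gamma$. Hence $\mathcal T\lesssim\Lambda^{-\gamma}$.

Exchanging $u_1$ and $u_3$ and using (iii) and \eqref{eq:base}, we get $\mathcal T\lesssim\Lambda^C\delta_3^\gamma$, since $\delta_3\ll1$ implies $\mu\sim n$. If $\mu\ll n$, we localize $u_1,u_2$ to boxes of size $\mu\times(c_1n)^3$. In each interacting pair one box has $|\xi'|\gtrsim n$. So (iv) and \eqref{eq:base} give $\mathcal T\lesssim\Lambda^C\mu^\gamma$.

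A geometric mean yields $\mathcal T\lesssim\eta^\gamma$ with $\eta=\mu\delta_1\delta_2\delta_3$. For $V^2_S$ functions, \eqref{eq:dec} and the $L^3$ estimate give
\[
\mathcal T\lesssim\sum_{k_1,k_2,k_3}\min\big(\eta^\gamma,\eta^{-C}2^{-(k_1+k_2+k_3)/3}\big)\lesssim\eta^{\gamma/2}.\qedhere
\]
\end{proof}

\section{A refined estimate and the local theory}\label{sec:loc}

We show that waves which are small in amplitude interact weakly, even if their mass is large. This rests on an algebraic property of the resonances.

\begin{lem}\label{lem:alg}
Let $\det\nabla^2\varphi(\xi)\ne0$, $v=\nabla\varphi(\xi)$ and $w\in\R^4$. Only for finitely many $s\in\R$ is there a $\zeta$ with
\[
\zeta_1(\xi_1+\zeta_1)\ne0,\qquad\nabla\varphi(\zeta)=v+sw,\qquad\varphi(\xi)+\varphi(\zeta)=\varphi(\xi+\zeta).
\]
\end{lem}
\begin{proof}
With $V=v+sw$, the last equation reads $\xi\cdot V+\zeta\cdot v=0$. If $w=0$, Euler's identity gives $3\varphi(\xi+\zeta)=v\cdot(\xi+\zeta)=0$, which is excluded.

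Let $w\ne0$ and $c=\zeta_1$. Then $\zeta'=V'/(2c)$, and
\[
12c^4-4V_1c^2+|V'|^2=0,\qquad s\,(2c\,\xi\cdot w+v'\cdot w')=-2v_1c^2-6\varphi(\xi)c-|v'|^2 .
\]
Suppose that infinitely many $s$ occur. By the first equation so do infinitely many $c$. By the second, $s$ and $\zeta$ are rational functions of $c$, so all equations hold identically in $c$. As $c\to\infty$, $V_1\ge3c^2$ forces $\xi\cdot w=0$, and $s$ is a quadratic polynomial. As $c\to0$, $|\zeta'|^2\le V_1$ stays bounded. Hence $\zeta=\zeta^0+ce$ with $e_1=1$. Since $\zeta\cdot v=-3\varphi(\xi)\ne0$, we have $e\cdot v=0$, and $\zeta^0,e$ are independent.

Both $\nabla^2\varphi(e)e$ and $\nabla^2\varphi(e)\zeta^0$ are multiples of $w$. So $\nabla^2\varphi(e)$ is singular, that is, $|e'|^2=3$. Now $\xi\cdot\nabla\varphi(e)=0$ gives $e'\cdot\xi'=-3\xi_1$, and $0=e\cdot v=|\xi'|^2-3\xi_1^2$. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:ref}
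Fix $\alpha_1,\alpha_2,\alpha_3$. Let $u_1,u_2,u_3$ run through bounded sequences in $V^2_S$ as in Theorem \ref{thm:tri}. If $\|u_1u_2\|_{L^2_{t,x}}\to0$, then $\iint u_1u_2u_3\to0$.
\end{prop}
\begin{proof}
Let $m$ be an even bump which equals $1$ on $A_{\alpha_3}$, and $D_I=\int_Ie^{-tS}m(D)(u_1u_2)\,dt$. By \eqref{eq:dec} and the $L^3$ estimate we may replace $u_3$ by a free wave on an interval. Absorbing the interval into $u_1$, we have to show that $\|D_\R\|^2=\sum_{I\sim J}\LR{D_I,D_J}\to0$.

The function $f(t)=\|u_1u_2\|_{L^{3/2}_x}$ is bounded in $L^{3/2}$. By \eqref{eq:disp}, $|\LR{D_I,D_J}|\lesssim a_Ia_J$ with $a_I=|I|^{-1/3}\int_If$. Splitting $f$ at height $|I|^{-2/3}$ gives the well-known bound $\sum_Ia_I^{7/4}\lesssim1$, cf.\ \cite{BV}. So it suffices that $\sup_{I\sim J}|\LR{D_I,D_J}|\to0$.

With $T=|I|$ we have $|\LR{D_I,D_J}|\le T\|u_1u_2\|_{L^2}^2$, so only large $T$ matter. Since $\|u_1u_2\|_{L^1(J\times\R^4)}\lesssim T$, it is enough, after a translation, to prove
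\begin{equation}\label{eq:K}
T\,\Big|\int_I\int K_{m^2}u_1u_2\,dxdt\Big|\to0\qquad(T\to\infty),
\end{equation}
uniformly over intervals $I\subset\{T\le|t|\le4T\}$ and bounded $u_1,u_2\in V^2_S$. By \eqref{eq:disp} the left-hand side is controlled by the $L^\infty_tL^2_x$ norms. So we may assume that $u_1,u_2$ are free waves.

Decompose the three factors smoothly into frequency cubes $q_1,q_2,q_3$ of small side $r$. Call a triple \emph{resonant} if it contains points with $\sum\xi^j=0$ and $|\sum\varphi(\xi^j)|\le Cr$. The other triples contribute $O_r(T^{-2})$ to the integral, by an integration by parts in $t$.

The pieces $K_{q_3}$ of the kernel are $O(T^{-2})$ uniformly in $r$. They satisfy \eqref{eq:ns}, and $\nabla\varphi$ is a local diffeomorphism on $\supp m$. Thus $W=\sum|K_{q_3}|\lesssim T^{-2}$ for $T\ge T(r)$. Let $W_{q_1}$ be the part of this sum over those $q_3$ which lie in a resonant triple with $q_1$. By Cauchy--Schwarz and Lemma \ref{lem:ray}, the resonant triples contribute at most
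\[
C\Big(\sum_{q_1}\iint W_{q_1}|u_{1,q_1}|^2\Big)^{\frac12}\Big(\sum_{q_2}\iint W|u_{2,q_2}|^2\Big)^{\frac12}\lesssim T^{-1}\big(\omega(r)+O_r(T^{-1})\big)^{\frac12}.
\]
Here $\omega(r)$ is the supremum, over $\xi\in A_{\alpha_1}$ and $|w|\lesssim1$, of the measure of the set of $|s|\sim1$ for which the two equations of Lemma \ref{lem:alg} hold up to $O(r)$, with some $\zeta\in\supp m$ such that $-\xi-\zeta$ is within $O(r)$ of $A_{\alpha_2}$. By compactness and Lemma \ref{lem:alg}, $\omega(r)\to0$ as $r\to0$. This proves \eqref{eq:K}.
\end{proof}

Write $\cB(u,v)=\int_{t_0}^te^{(t-t')S}\partial_1(uv)\,dt'$.

\begin{cor}\label{cor:B}
Uniformly in the time interval,
\begin{equation}\label{eq:dy}
\|P_{N_3}\cB(P_{N_1}u,P_{N_2}v)\|_{V^2_S}\lesssim(N_{\min}/N_{\max})^\gamma\|P_{N_1}u\|_{V^2_S}\|P_{N_2}v\|_{V^2_S},
\end{equation}
and for every $\e>0$,
\begin{equation}\label{eq:B}
\|\cB(u,v)\|_Y\le(\e\|u\|_Y+C_\e\|u\|_Z)\|v\|_Y .
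\end{equation}
If $u\in Y$, $v_k$ is bounded in $Y$ and $v_k(t)\rightharpoonup0$ for every $t$, then $\|\cB(u,v_k)\|_Y\to0$.
\end{cor}
\begin{proof}
Summing Theorem \ref{thm:tri} gives \eqref{eq:dy}. It also shows that the pieces with $\lambda_{\min}\delta_1\delta_2\delta_3\le\eta N_{\max}$ contribute $O(\eta^{\gamma/2})$ to the norm of $\cB$ on $Y$. Up to dilation, only finitely many pieces remain.

Let $u_k,v_k$ be bounded in $Y$ with $\|u_k\|_Z\to0$. By an $L^5\times L^{10/3}$ estimate and Proposition \ref{prop:ref}, the remaining contributions to $\|P_N\cB(u_k,v_k)\|_{V^2_S}$ tend to zero in $\ell^\infty_N$. They are bounded in $\ell^1_N$, so they tend to zero in $\ell^2_N$. This gives \eqref{eq:B}. For the last claim we may assume that $u$ has finitely many dyadic pieces. Then we use that $P_Nv_k$ is bounded in $L^4\cap L^\infty$ and tends to zero pointwise.
\end{proof}

Since the $Z$ norm can be made small by subdividing the time interval, \eqref{eq:B} and the contraction principle yield the usual critical local theory.
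\begin{enumerate}
\item[(L1)] If $\|f\|_{L^2}\le R$ and $\|e^{tS}f\|_{Z(I)}\le\eta(R)$, then $u=e^{tS}f-\cB(u,u)$ has a unique solution in $Y(I)$, and $\|u\|_{Y(I)}\lesssim R$. Here $t_0=\pm\infty$ is allowed.
\item[(L2)] The $Y(I)$ norm of a solution is bounded in terms of its mass and its $Z(I)$ norm. If the $Z$ norm is finite towards one end of the lifespan, this end is infinite and $e^{-tS}u(t)$ converges there.
\item[(L3)] If $\|\tilde u\|_{Y(I)}\le R$ and $\tilde u$ solves the integral equation up to an error of norm $\e\le\e(R)$ in $Y(I)$, then the exact solution exists on $I$ and $\|u-\tilde u\|_{Y(I)}\le C(R)\e$.
\end{enumerate}
The solution map is smooth and commutes with translations. Hence $H^k$ regularity persists, with continuous dependence, and $M$ and $E$ are conserved. The existence time in (L1) is uniform on bounded subsets of $H^1$. So by \eqref{eq:GN},
\begin{equation}\label{eq:H1}
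H^1\text{ solutions with }M(u)<M(Q)\text{ are global, and }\|\nabla u(t)\|_{L^2}^2\sim E(u).
\end{equation}

\section{Minimal solutions and the proof of Theorem \ref{thm:red}}\label{sec:min}

Let $m_c$ be the supremum of all $m$ such that the $Z$ norms of solutions of mass $\le m$ are uniformly bounded. By (L1), $m_c>0$. In this section we assume that $m_c<M(Q)$.

\begin{lem}\label{lem:PS}
Let $u_k$ be solutions with $\limsup M(u_k)\le m_c$ whose $Z$ norms tend to infinity on both sides of $t=0$. Then, after translations and dilations, a subsequence of $u_k(0)$ converges in $L^2$.
\end{lem}
\begin{proof}
By (L1) and \eqref{eq:L4} we may assume that $e^{t_kS}u_k(0)\rightharpoonup f\ne0$, with $t_k\equiv0$ or $t_k\to\pm\infty$. Put $r_k=u_k(0)-e^{-t_kS}f$. Then $\limsup M(r_k)\le m_c-M(f)$, so the solutions $R_k$ with data $r_k$ are bounded in $Y(\R)$.

Along a subsequence, $R_k(t_k+t)\rightharpoonup R(t)$ for every $t$. The limit is a solution, because by \eqref{eq:dy} the high frequencies contribute little to a fixed frequency. We claim that $R=0$. This is clear if $t_k\equiv0$. If $t_k\to\pm\infty$, we argue as in \cite{Ta2}. For $\hat g\in C_c^\infty(\{\xi_1\ne0\})$ and any solution $u$,
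\begin{equation}\label{eq:rad}
\frac d{dt}\LR{u,e^{tS}g}=\LR{u^2,\partial_1e^{tS}g}=O\big(M(u)\LR t^{-3/2}\big).
\end{equation}
Apply this to $R_k(t_k+\cdot)$ and use $e^{t_kS}r_k\rightharpoonup0$. It follows that the scattering state of $R$ at $\mp\infty$ vanishes, and the claim is proved.

Suppose that $M(f)<m_c$. Let $U\in Y(\R)$ be the solution with $U(-t_k)-e^{-t_kS}f\to0$. By Corollary \ref{cor:B} and (L3), $u_k$ is close to $U(\cdot-t_k)+R_k$ in $Y(\R)$, a contradiction. Hence $r_k\to0$. If $t_k\to\pm\infty$, then (L1) bounds $u_k$ on a half-line. So $t_k\equiv0$.
\end{proof}

Let $\cA$ be the set of data of mass $m_c$ whose solution has infinite $Z$ norm in both time directions. By Lemma \ref{lem:PS} and (L3), $\cA$ is non-empty, closed, invariant under the flow, and compact modulo translations and dilations. For $f\ne0$ define a width $\rho(f)$ and a centre $X(f)$ by
\begin{equation}\label{eq:par}
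\|e^{\rho^2\Delta/2}f\|_{L^2}^2=\tfrac12M(f),\qquad\int\tanh\Big(\frac{x_j-X_j}{\rho}\Big)f^2dx=0\quad(1\le j\le4).
\end{equation}
These functions are continuous and equivariant. So $\{f\in\cA:\rho=1,\ X=0\}$ is compact.

For a solution in $\cA$, define $t_j$ by $\int_0^{t_j}\rho^{-3}dt=j$, $j\in\Z$, and let $\rho_j=\rho(u(t_j))$. By compactness, the intervals $[t_j,t_{j+1}]$ exhaust the lifespan. On each of them $\rho\sim\rho_j$, and $X$ varies by $O(\rho_j)$.

\begin{prop}\label{prop:H1}
There is an $H^1$ solution in $\cA$ with $\int_0^T\rho^{-2}dt\gtrsim T$ for all $T>0$.
\end{prop}
\begin{proof}
For $\chi=\chi(x_1)$, smooth solutions obey Kato's identity \cite{Ka}
\begin{equation}\label{eq:kato}
\frac d{dt}\int\chi u^2=-\int\chi'\big(3(\partial_1u)^2+|\nabla'u|^2-\tfrac43u^3\big)+\int\chi'''u^2 .
\end{equation}
Let $\chi$ be a translate of $\chi_L=L\tanh(\cdot/L)$. A solution in $\cA$ is the sum of a function of size $O_\e(\rho^{-2})$ and one of $L^2$ norm $\le\e$. The same holds for its smooth approximations. The contribution of the small part to $\int\chi'u^3$ is absorbed by Sobolev's inequality for $\sqrt{\chi'}u$. Hence, on compact intervals,
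\begin{equation}\label{eq:sm}
\int_J\int\chi'|\nabla u|^2\lesssim\sup_{t\in\partial J}\Big|\int\chi u^2\Big|+\int_J(\rho^{-2}+L^{-2})\,dt .
\end{equation}
Fix a solution in $\cA$.

\emph{Case 1: for every $K$ there is $i$ with $\rho_j\le2\rho_i$ for $|j-i|\le K$.} Passing to a limit, we may assume that $\rho\lesssim1$ for all times.

If $\sum\rho_j<\infty$, then the lifespan is finite, $X$ is bounded and $\rho\to0$ at both ends. In \eqref{eq:sm} we let $J$ exhaust the lifespan and then let $L\to\infty$. This gives $u(t)\in H^1$ for some $t$, contrary to \eqref{eq:H1}.

So there are intervals $J=[t_i,t_k]$ with $L:=\int_J\rho^{-2}dt\to\infty$. Centre $\chi_L$ at $X_1(t_i)$ and let $G(t)=\int\chi'|\nabla u|^2-C\rho^{-2}$. For large $C$, \eqref{eq:sm} gives $\int_JG\le-L$. Let $t_*$ maximize $\int_{t_i}^tG$ on $J$. Then $\int_{t_*}^tG\le0$ for $t\in[t_*,t_k]$, and $C\int_{t_*}^{t_k}\rho^{-2}\ge L$. Also $\chi'\gtrsim1$ within distance $L$ of $X_1(t_*)$. We translate and rescale at time $t_*$ and pass to a limit. The result is a solution in $\cA$ with
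\[
\int_0^T\|\nabla u\|_{L^2}^2dt\lesssim\int_0^T\rho^{-2}dt
\]
for all $T>0$ in its lifespan. By \eqref{eq:H1} it has the required property.

\emph{Case 2: otherwise.} We show that this is impossible, adapting the treatment of self-similar solutions in \cite{KTV}. There is $K$ with $\max_{|j-i|\le K}\rho_j>2\rho_i$ for all $i$. If we pass repeatedly from $i$ to a maximizing $j$, all steps have the same sign. After the reflection $(t,x)\mapsto(-t,-x)$, if necessary, $\rho_j\gtrsim2^{(j-i)/K}\rho_i$ for $j\ge i\ge0$. After a time translation, $\rho\sim t^{1/3}$ on $[1,\infty)$.

By compactness, $\|P_Nu\|_{V^2_S([t,2t])}\le\omega(Nt^{1/3})$, where $\omega$ is bounded and decreases to $0$. For large $H$ let
\[
s(T)=\sup\big\{\|P_Nu\|_{V^2_S([t,T])}:\ 1\le t\le T,\ Nt^{1/3}\ge H\big\}.
\]
For such $N,t$ and $N'\le N$ we have $\|P_{N'}u\|_{V^2_S([t,T])}\lesssim s(T)+\log(2N/N')\,\omega(HN'/N)$. Duhamel's formula from time $T$ and \eqref{eq:dy} give
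\[
s(T)\lesssim\omega_1(H)+\big(s(T)+\omega_1(H)\big)^2,\qquad \omega_1(H)=\sum_{k\ge0}2^{-\gamma k}(k+1)\,\omega(2^{-k}H).
\]
Here $\omega_1(H)\to0$ as $H\to\infty$. Since $s(2T)\lesssim s(T)+\omega(H)$, induction shows that $s(T)\lesssim\omega_1(H)$ for all $T$.

Now let $T\to\infty$, so that $P_Nu(T)\to0$. For $b_N=\|P_Nu\|_{V^2_S([1,\infty))}$ and large $N$, \eqref{eq:dy} gives $b_N\lesssim\omega_1(N)\sup_{N'\ge N/8}b_{N'}$. Hence $b_N\lesssim N^{-2}$. Thus $u(t)\in H^1$ and $\|\nabla u(t)\|_{L^2}\to0$ as $t\to\infty$, which contradicts \eqref{eq:H1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:red}]
A scattering solution which is bounded in $H^1$ tends to zero in $L^3$. So (a) implies (b). If (a) fails, then $m_c<m$. By compactness $\|f\|_{L^3}^3\gtrsim\rho(f)^{-2}$ on $\cA$, so Proposition \ref{prop:H1} contradicts (b).
\end{proof}

\section{Averaged fluxes and the proof of Theorem \ref{thm:main}}\label{sec:rig}

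By (L1)--(L3) it suffices to show that $m_c>\frac5{16}M(Q)$. Assume the contrary. For $f\in H^1$ put
\begin{gather*}
a=\|\partial_1f\|_{L^2}^2,\qquad b=\|\nabla'f\|_{L^2}^2,\qquad p=\int f^3,\qquad \mathcal J=3a+b-\tfrac43p,\\
\mathcal F=\int\tfrac12(\Delta f+f^2)^2+|\nabla\partial_1f|^2-2f(\partial_1f)^2\qquad(f\in H^2).
\end{gather*}

Let $E_0$ be the energy of the solution in Proposition \ref{prop:H1}. Equip
\[
\Omega=\{f\in\cA\cap H^1:\ X(f)=0,\ E(f)\le E_0\}
\]
with the $L^2$ topology. This set is bounded in $H^1$, so $\rho\gtrsim1$ on it, and the sublevel sets of $\rho$ are compact. For $f\in\Omega$ let $u$ be the solution, $X(t)$ its centre, and $\Phi_tf=u(t,\cdot+X(t))$. Then $\Phi$ is a continuous flow on $\Omega$. Differentiating \eqref{eq:par} and using compactness gives $|\dot\rho|\lesssim\rho^{-2}$ and $|\dot X|\lesssim1$.

The orbit from Proposition \ref{prop:H1} spends a positive fraction of its time in a compact subset of $\Omega$. So a vague limit of its time averages is a non-zero invariant measure. We fix an ergodic invariant probability measure $\nu$ on $\Omega$, with expectation $\E$. Then $M$ and $E>0$ are almost surely constant. Moreover, almost surely $X(t)/t\to v:=\E X(1)$ as $t\to\pm\infty$.

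\begin{lem}\label{lem:flux}
Let $c=-v_1$. Then $c>0$, $f\in H^2$ almost surely, $\E\mathcal J=cM$ and $\E\mathcal F\le cE$.
\end{lem}
\begin{proof}
Use \eqref{eq:kato} with the moving weight $\chi=\chi_L(x_1-X_1(t))$, integrate over $[0,1]$ and take the expectation. The boundary terms cancel, and $L\to\infty$ gives $\E\mathcal J=cM$. By \eqref{eq:GN} for $f(\sqrt3x_1,x')$,
\[
\tfrac43p\le2\cdot3^{-1/4}\big(M/M(Q)\big)^{1/2}(3a+b).
\]
Since $\frac5{16}<\frac{\sqrt3}4$, we get $c>0$.

For smooth solutions, a fixed weight and $e=\frac12|\nabla u|^2-\frac13u^3$,
\[
\frac d{dt}\int\chi e=-\int\chi'\Big(\tfrac12(\Delta u+u^2)^2+|\nabla\partial_1u|^2-2u(\partial_1u)^2\Big)+\frac12\int\chi'''(\partial_1u)^2 .
\]
Here $\int\chi'|u|(\partial_1u)^2\lesssim\|u\|_{L^4}\|\partial_1u\|_{L^2}\|\sqrt{\chi'}\partial_1u\|_{H^1}$ is of lower order. So the integrated identity extends to $H^1$ solutions as an inequality. We average it with the moving weight as above. This bounds the expectation of the two squares uniformly in $L$, and $L\to\infty$ completes the proof.
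\end{proof}

\begin{lem}\label{lem:pin}
There is a measurable $z:\Omega\to\R^3$ such that, for every $t$, almost surely $X'(t)+z(\Phi_tf)=z(f)$.
\end{lem}
\begin{proof}
The maps $F(f,y)\mapsto F(\Phi_tf,y-X'(t))$ form a unitary group on $L^2(\Omega\times\R^3)$. Let $\bar F$ be the limit of the time averages of $e^{-|y|^2}$. If $\bar F\ne0$, then by ergodicity $\bar F(f,\cdot)\ne0$ almost surely. In this case the equations $\int\tanh(y_j-z_j)\bar F(f,y)^2dy=0$ define a suitable $z$. So assume that $\bar F=0$. Pairing with $e^{-|y|^2}$, we see that
\begin{equation}\label{eq:wander}
\frac1T\int_{-T}^T\nu\big(|X'(s)|\le r\big)\,ds\to0\quad(T\to\infty)\qquad\text{for every }r .
\end{equation}
We derive a contradiction by testing $u^2$ against long waves.

Fix even bumps $\psi_1(\xi_1),\psi_2(\xi')\ge0$ which equal $1$ near the origin. For $0<\theta\le\e\le1$ define the real free wave
\begin{gather*}
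K_\theta(t,x)=\theta\,k(\theta\e^2t,\theta x_1,\e x'),\\
k(\tau,y)=\int\psi_1(\xi_1)\psi_2(\xi')\,e^{iy\cdot\xi+i\tau(\xi_1|\xi'|^2+\theta^2\e^{-2}\xi_1^3)}d\xi .
\end{gather*}
Uniformly in the parameters, $|k|\lesssim\int\LR{\tau\xi_1}^{-3/2}\psi_1\,d\xi_1\lesssim\LR\tau^{-1}$, and $|k|\lesssim\LR y^{-2}$ for $|y|\ge C|\tau|$. Choose $C_0$ such that
\[
G=\{f:\ |X_1(t)|\ge\tfrac c2|t|-C_0\text{ for all }t\}
\]
has positive measure. Put
\[
\Psi_\theta(x)=\int_\R1_G(\Phi_sf)\,K_\theta(-s,x-X(s))\,ds,\qquad I(\theta,\e)=\E\int\Psi_\theta f^2dx .
\]

\emph{Step 1: $|\Psi_\theta|\lesssim1$ for small $\e$.} Any two times in the integral satisfy $|X_1(s)-X_1(s')|\ge\frac c2|s-s'|-C_0$. Hence the bound $\theta\LR{\theta(x_1-X_1(s))}^{-2}$ integrates to $O(1)$. There remain the times with $|x_1-X_1(s)|\le C\e^2|s|$. If $s_0$ is one of them with $|s_0|$ minimal, all of them lie within $O(\e^2|s_0|+1)$ of $s_0$. They contribute $\lesssim\theta\LR{\theta\e^2s_0}^{-1}(\e^2|s_0|+1)\lesssim1$.

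\emph{Step 2: $I(\theta,\e)$ does not depend on $\theta$.} We have $K_\theta-K_{\theta'}=\partial_1e^{tS}g$ with $\hat g\in C_c^\infty(\{\xi_1\ne0\})$. By invariance of $\nu$ and \eqref{eq:rad},
\[
I(\theta,\e)-I(\theta',\e)=\E\Big[1_G\iint u^2\,\partial_1e^{tS}g\Big]=\E\Big[1_G\,\LR{u,e^{tS}g}\big|_{t=-\infty}^{t=\infty}\Big].
\]
Almost every orbit returns to a compact subset of $\Omega$ at arbitrarily large positive and negative times. So both limits vanish.

\emph{Step 3: two limits.} For almost every $f$ and every $x$, we have $|x_1-X_1(s)|\ge\frac c2|s|$ for large $|s|$, so that the bound $|k|\lesssim\LR y^{-2}$ applies. For $\theta=\e\to0$, the ergodic theorem gives
\[
\Psi_\e(x)\to\nu(G)\int k(0,-sv)\,ds .
\]
This is a positive multiple of the integral of $\psi_1\psi_2$ over $v^\perp$. By Step 1 and dominated convergence, $I(\e,\e)>0$ for some small $\e$.

Fix this $\e$ and let $\theta\to0$. Then
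\[
|\Psi_\theta(x)|\lesssim\theta\int\LR{\theta s}^{-3/2}\LR{\e(x'-X'(s))}^{-1/2}ds+o(1),
\]
which tends to zero in probability by \eqref{eq:wander}. So $I(\theta,\e)\to0$, contrary to Step 2.
\end{proof}

\begin{lem}\label{lem:vir}
$\E(2b-p)=0$.
\end{lem}
\begin{proof}
Let $h_j=\chi_L(x_j-z_j(f))$ for $j=2,3,4$, and $\Lambda=h\cdot\nabla'+\frac12\operatorname{div}h$. Let $\Pi$ be the projection to $|\xi_1|>\theta$. The function $V(f)=\LR{\partial_1^{-1}\Pi f,\Lambda f}$ is bounded on $\Omega$. By Lemma \ref{lem:pin}, the weight $h$ does not move along a solution. Therefore
\begin{align*}
\dot V=-2\LR{\Pi(\Delta u+u^2),\Lambda u}={}&2\sum_{j=2}^4\int h_j'\,(\partial_j\Pi u)^2-\frac13\int(\operatorname{div}h)\,u^3\\
&+2\LR{(1-\Pi)u^2,\Lambda u}+O(L^{-2}).
\end{align*}
The expectation of this vanishes. We let $\theta\to0$, using $u^2\in L^2$, and then $L\to\infty$.
\end{proof}

The first two terms in the next lemma form Tao's functional \cite{Ta1}.

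\begin{lem}\label{lem:ineq}
If $f\in H^2(\R^4)$ and $0<M\le\frac5{16}M(Q)$, then
\[
M\mathcal F-E\mathcal J+2E(2b-p)\ge\tfrac3{26}\,b^2 .
\]
\end{lem}
\begin{proof}
By Cauchy--Schwarz, $M\|\Delta f+f^2\|_{L^2}^2\ge(a+b-p)^2$. Since $2E=a+b-\frac23p$,
\[
\tfrac12(a+b-p)^2-E\mathcal J+2E(2b-p)=-a^2+ab-\tfrac13ap+\big(2b^2-\tfrac73bp+\tfrac{13}{18}p^2\big).
\]
The last bracket is at least $\frac3{26}b^2$. Put $k^2=a/M$, so that $\|\partial_1^2f+k^2f\|_{L^2}^2=\|\partial_1^2f\|_{L^2}^2-a^2/M$. It remains to show
\begin{equation}\label{eq:last}
\int2f(\partial_1f)^2+\tfrac13k^2f^3\le\int(\partial_1^2f+k^2f)^2+|\nabla'\partial_1f|^2+k^2|\nabla'f|^2 .
\end{equation}
Consider the envelope $g=(f^2+k^{-2}(\partial_1f)^2)^{1/2}$, which has mass $2M$. We have $k^2g\,\partial_1g=\partial_1f\,(\partial_1^2f+k^2f)$, so $k|\partial_1g|\le|\partial_1^2f+k^2f|$. Hence the right-hand side of \eqref{eq:last} is at least $k^2\|\nabla g\|_{L^2}^2$.

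With $s=f/g\in[-1,1]$, the integrand on the left is $k^2g^3(2s-\frac53s^3)\le\frac43\sqrt{2/5}\,k^2g^3$. By \eqref{eq:GN}, its integral is at most
\[
\frac43\sqrt{\frac25}\cdot\frac32\Big(\frac{2M}{M(Q)}\Big)^{\frac12}k^2\|\nabla g\|_{L^2}^2=\Big(\frac{16M}{5M(Q)}\Big)^{\frac12}k^2\|\nabla g\|_{L^2}^2 .\qedhere
\]
\end{proof}

By Lemmas \ref{lem:flux} and \ref{lem:vir}, the left-hand side in Lemma \ref{lem:ineq} has expectation at most $McE-EcM=0$. But $b>0$ on $\Omega$. This contradiction proves Theorem \ref{thm:main}.

\end{document}
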